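# There may be no P-points after adding $\aleph_\omega$ random reals to a model of GCH

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dow and Guzmán proved that there are P-points after adding fewer than $\aleph_\omega$ random reals to any model of CH. We show that this bound is optimal. Relative to infinitely many supercompact cardinals, there is a model of GCH over which adding $\aleph_\omega$ or more random reals yields a model with no P-points. Thus the theorem claimed by P. E. Cohen in 1979, that every random extension of a model of CH contains a P-point, is independent of ZFC. We also show that its failure requires large cardinals.

## 1. Introduction

A nonprincipal ultrafilter $W$ on $\omega$ is a *P-point* if for all $Y_0,Y_1,\ldots\in W$ there is $Y\in W$ with $Y\setminus Y_k$ finite for every $k$. P-points exist under CH. Shelah showed that they need not exist [Wi], and Chodounský and Guzmán showed that there are none in the Silver models [CG, CGV].

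Let $\mathbb B_\nu$ be the measure algebra adding $\nu$ random reals. Does CH imply that $\mathbb B_\nu$ forces the existence of a P-point? P. E. Cohen [Co] published a positive answer for every $\nu$, but his proof has a gap (see [CG]). The following results are known.

* Kunen showed that the answer is positive for every $\nu$ if one first adds $\omega_1$ Cohen reals (unpublished; see [DG]).
* Dow [Do] gave a positive answer for $\nu=\omega_2$ under $\mathrm{CH}+\square_{\omega_1}$.
* Borodulin-Nadzieja and Sobota [BS] showed that under CH every $\mathbb B_\nu$ forces the existence of a P-measure, the measure-theoretic weakening of a P-point. They proposed Canjar ultrafilters as candidates for extension to a P-point.
* Borodulin-Nadzieja, Cancino-Manríquez and Morawski [BCM] obtained random extensions without P-points, over a specially constructed model in which CH fails.
* Dow and Guzmán [DG] gave a positive answer from CH alone for every $\nu<\aleph_\omega$. This is the best previous result on the question.

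We settle all the remaining cases.

**Theorem A.** *Assume GCH and that there are infinitely many supercompact cardinals. Then there is a forcing extension in which GCH holds and, for every cardinal $\nu\ge\aleph_\omega$, the algebra $\mathbb B_\nu$ forces that there are no P-points.*

The assumption of GCH costs nothing, since it can be forced while preserving supercompactness. By [DG], over the model of Theorem A the algebra $\mathbb B_\nu$ forces the existence of a P-point **if and only if $\nu<\aleph_\omega$**. In particular, the P-measure of [BS] cannot in general be improved to a P-point, whether by Canjar ultrafilters or otherwise.

Some large cardinal hypothesis is necessary. This follows from a short adaptation of the method of [Co, Do, DG].

**Theorem B.** *If CH holds and $0^\#$ does not exist, then every $\mathbb B_\nu$ forces that there is a P-point.*

**Outline.** Consider the position of the largest term in a long list of random reals. Sliding the list by $\ell$ places usually lowers this position by $\ell$. A P-point predicts such positions modulo $2^k$, and the predictions can be recorded in the ground model (§2). We force a generic array of lists, which we can make copy a ground-model array along an arbitrarily slow diagonal, with shifts chosen to contradict the predictions (§4). This works because the shifts are invisible on Ramsey-homogeneous sets (§3, §5). Supercompactness lets one forcing handle all names for P-points at once (§6).

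The diagonalization is inspired by [Wi, CG]. Reflecting from a large cardinal and then collapsing is an idea from [HJS, LMS]. Lemma 4.1 uses the accept/reject method of [GP]. For standard facts about collapses and elementary embeddings, see [Cu].

**Conventions.** "Almost all" means all but finitely many. A preorder is *${\le}\theta$-closed* if every decreasing sequence of length at most $\theta$ has a lower bound.

## 2. Certificates

Fix an infinite cardinal $\nu$. We take $\mathbb B_\nu$ to be the measure algebra of $2^{\nu\times\omega}$, with measure $\Pr$. It adds independent random reals $r_\alpha\in2^\omega$ for $\alpha<\nu$. We treat names for integers as random variables.

List the pairs $(k,n)$ with $k\le n<\omega$ by increasing $n$ and, for fixed $n$, by **decreasing** $k$. We identify the $i$-th pair with $i\in\omega$, and call $k$ its *column* and $n$ its *row*. For $i=(k,n)$ put
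$$m_i=2^k,\qquad N_i=2^{i+1}m_i .$$

An *array* is an element of $\prod_i[\nu]^{N_i}$. A *long array* is an element of $\prod_i[\nu]^{N_i+m_i}$. If $x$ is a long array, $x(i)=\{\alpha_0<\alpha_1<\cdots\}$ and $\ell<m_i$, let
$$x(i)^\ell=\{\alpha_\ell,\ldots,\alpha_{\ell+N_i-1}\}.$$
We write $x^0$ for the array $\langle x(i)^0:i<\omega\rangle$.

For $z=\{\alpha_0<\cdots<\alpha_{N-1}\}\subseteq\nu$, let $\operatorname{pos}(z)$ be the index $p<N$ for which $r_{\alpha_p}$ is lexicographically largest. This random variable is uniformly distributed. For every long array $x$, the algebra $\mathbb B_\nu$ forces that for almost all $i$,
$$\operatorname{pos}(x(i)^\ell)=\operatorname{pos}(x(i)^0)-\ell\quad\text{for all }\ell<m_i. \tag{1}$$
Indeed, (1) holds whenever $m_i\le\operatorname{pos}(x(i))<N_i$. This fails with probability $2m_i/(N_i+m_i)\le2^{-i}$, so the Borel–Cantelli lemma applies.

A *label* is a pair $(h,e)$, where $h\in\omega$ and $e:2^F\to\omega$ for some finite $F\subseteq\nu\times\omega$. We call $h$ its *height*, and we regard $e$ as a random variable. Let $C_\nu$ be the set of labels. Labels are finite objects, so $C_\nu$ is unchanged by forcing. Write $\equiv_k$ for congruence modulo $2^k$.

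**Definition.** Let $\dot W$ be a $\mathbb B_\nu$-name for a nonprincipal ultrafilter on $\omega$. A sequence $\langle(h_k,e_k):k<\omega\rangle\in C_\nu^\omega$ is a *$\dot W$-certificate* for an array $y$ if $\mathbb B_\nu$ forces the following: there is $Y\in\dot W$ such that, for almost all $k$,
$$\operatorname{pos}(y(k,n))\equiv_k e_k\quad\text{for all }n\in Y\text{ with }n\ge\max(k,h_k). \tag{2}$$

**Lemma 2.1.** *If $\dot W$ is forced to be a P-point, then every array has a $\dot W$-certificate.*

*Proof.* In the extension, let $\varepsilon_k<2^k$ be such that
$$Y_k=\{n\ge k:\operatorname{pos}(y(k,n))\equiv_k\varepsilon_k\}\in W.$$
Choose $Y\in W$ and $f\in\omega^\omega$ with $Y\setminus f(k)\subseteq Y_k$ for all $k$. In the ground model, fix names for these objects. Choose labels $(h_k,e_k)$ with $\Pr(\dot f(k)>h_k)\le2^{-k}$ and $\Pr(\dot\varepsilon_k\ne e_k)\le2^{-k}$. By Borel–Cantelli they form a certificate. ∎

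For labels $c=(h,e)$ and $d=(h',e')$, let $\operatorname{sh}(k,c,d)$ be the least $\ell<2^k$ such that
$$\Pr(e'\equiv_k e-\ell)\le2^{-k}.$$
It exists because these $2^k$ events are disjoint. Its value is absolute.

**Definition.** Let $x$ be a long array, $y$ an array, and $c,d\in C_\nu^\omega$. We say that $(y,d)$ *defeats* $(x,c)$ if for every $K$, for almost all $n$, there is $k\in[K,n]$ such that $c(k)$ and $d(k)$ have height at most $n$ and
$$y(k,n)=x(k,n)^{\operatorname{sh}(k,c(k),d(k))}.$$

**Lemma 2.2.** *If $c$ is a $\dot W$-certificate for $x^0$ and $d$ is a $\dot W$-certificate for $y$, then $(y,d)$ does not defeat $(x,c)$.*

*Proof.* Suppose it does. Write $c(k)=(h_k,e_k)$, $d(k)=(h'_k,e'_k)$ and $\ell_k=\operatorname{sh}(k,c(k),d(k))$.

Work in the random extension, and let $Y,Y'\in W$ witness the two certificates. By Borel–Cantelli, $e'_k\not\equiv_k e_k-\ell_k$ for almost all $k$. Fix $K$ such that this, and (2) for both certificates, hold for all $k\ge K$.

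The set $Y\cap Y'$ is infinite. Take $n\in Y\cap Y'$ so large that (1) holds throughout row $n$ and some $k\in[K,n]$ is as in the definition of defeat. Then
$$e'_k\equiv_k\operatorname{pos}(y(k,n))=\operatorname{pos}(x(k,n)^0)-\ell_k\equiv_k e_k-\ell_k,$$
a contradiction. ∎

## 3. Ramsey systems

**Definition.** A *Ramsey system* is a sequence $s=\langle\theta_i,Q_i,A_i:i<\omega\rangle$ of the following kind. The $\theta_i$ are strictly increasing infinite cardinals, and we put $Z_i=[\theta_{i+1}]^{N_i}$. Each $Q_i$ is a ${\le}\theta_i$-closed preorder with a largest element $1$. Each $A_i:Q_i\to\mathcal P(Z_i)$ satisfies:

* **(R1)** $A_i(1)=Z_i$, and $q'\le q$ implies $A_i(q')\subseteq A_i(q)$.
* **(R2)** Each $A_i(q)$ includes $[H]^{N_i}$ for some infinite $H\subseteq\theta_{i+1}$.
* **(R3)** For all $q\in Q_i$ and $B\subseteq Z_i$ there is $q'\le q$ such that $A_i(q')$ is included in $B$ or disjoint from $B$.

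We construct such a system in §5. For this section and the next, fix one.

Let $Q=\prod_iQ_i$, ordered coordinatewise. It is ${\le}\theta_0$-closed. Write $b\le^*a$ if $b_i\le a_i$ for almost all $i$. Put
$$X_s=\prod_i[\theta_{i+1}]^{N_i+m_i}.$$
Say that $x\in X_s$ *fits* $a\in Q$ *at* $i$ if $[x(i)]^{N_i}\subseteq A_i(a_i)$.

**Lemma 3.1.** *Suppose $X_s$ is partitioned into at most $\theta_0$ pieces, and $a\in Q$. Then there are a piece $S$ and $a'\le a$ such that, for every $b\le^*a'$, some $x\in S$ fits $b$ at almost all $i$.*

*Proof.* Since we may change finitely many coordinates of $b$, it suffices to find $S$ and $a'\le a$ such that every $b\le a'$ is fitted at all $i$ by some member of $S$.

Suppose there are no such $S$ and $a'$. Using closure, build a decreasing sequence below $a$ that contains, for each piece $S$, a term that no member of $S$ fits at all $i$. Let $b$ be a lower bound. By (R2), some $x\in X_s$ fits $b$ at all $i$. By (R1), it fits every term of the sequence at all $i$. So $x$ lies in no piece, a contradiction. ∎

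## 4. Adding a generic array

A *tree* is a nonempty subset of $\bigcup_i\prod_{i'<i}Z_{i'}$ closed under initial segments. The *level* of a node is its length, and its row and column are those of its level. There are at most $\theta_i$ nodes of level $i$.

A condition in $\mathbb P_s$ is a pair $(a,T)$, where $a\in Q$ and $T$ is a tree such that:

* **(P1)** For each $t\in T$ of level $i$, the set $\{z:t^\frown z\in T\}$ is either $A_i(a_i)$ or a singleton. We call $t$ *free* in the first case and *fixed* in the second.
* **(P2)** Every branch of $T$ has only finitely many fixed nodes in each column.

Put $(b,U)\le(a,T)$ if $b\le^*a$ and $U\subseteq T$.

We use two ways of strengthening a condition $(a,T)$. For $t\in T$, let $T_t$ consist of the nodes of $T$ comparable with $t$. For $b\le a$, let $T^b$ be obtained by keeping only the successors in $A_i(b_i)$ at each free node of level $i$. Both $(a,T_t)$ and $(b,T^b)$ are conditions below $(a,T)$.

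For each $i$, the conditions with only one node of level $i$ are dense. Hence a generic filter $g$ determines a sequence $y_g\in\prod_iZ_i$ that is a branch of every tree appearing in $g$.

Say that $(b,U)$ *captures* a dense open set $D\subseteq\mathbb P_s$ if every branch of $U$ has a node $t$ with $(b,U_t)\in D$. This property passes to stronger conditions. Both capturing and (P2) assert that certain sets of nodes contain no infinite chain. By absoluteness of well-foundedness, **they also apply to branches in generic extensions**.

**Lemma 4.1.** *Let $D_m$, for $m<\omega$, be dense open subsets of $\mathbb P_s$. Every condition has an extension that captures every $D_m$.*

*Proof.* Write $(b,U)\le_m(a,T)$ if $b\le a$, $U\subseteq T$, and every node of $U$ in a column $<m$ that is free in $T$ is free in $U$.

*Claim.* For every $(a,T)$, every $m$ and every dense open $D$, some $(b,U)\le_m(a,T)$ captures $D$.

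For $b\le a$ and $t\in T$, say that $b$ *accepts* $t$ if there is $U\subseteq T_t$ such that:

* $(b,U)$ is a condition capturing $D$;
* every node $t'\supseteq t$ of $U$ in a column $<m$ that is free in $T$ is free in $U$.

Say that $b$ *rejects* $t$ if no $b'\le b$ accepts $t$. Both properties persist when $b$ is strengthened; for acceptance, replace $U$ by $U^{b'}$. Acceptance of $t$ depends only on the coordinates $b_i$ with $i\ge|t|$, since changing the others turns $(b,U)$ into an equivalent condition.

There is $b\le a$ that accepts or rejects each $t\in T$. To find it, at stage $i$ go through the at most $\theta_i$ nodes of level $i$, strengthening only coordinates $\ge i$. These coordinates are ${\le}\theta_i$-closed, and each coordinate is changed during only finitely many stages.

By (R3) and closure, we can further strengthen each $b_i$ so that, for every free $t\in T$ of level $i$, the nodes $t^\frown z$ with $z\in A_i(b_i)$ are either all accepted or all rejected.

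If all immediate successors in $T^b$ of a node $t\in T^b$ are accepted, then $t$ is accepted: take the union of the witnessing trees. So if the root is rejected, then every node of $T^b$ is rejected.

Suppose this happens, and take $(b',U)\le(b,T^b)$ in $D$. There is $t\in U$ such that $b'_i\le b_i$ for all $i\ge|t|$ and $U$ has no fixed node $t'\supseteq t$ in a column $<m$. Otherwise we could build a branch of $U$ with infinitely many fixed nodes in columns $<m$, contrary to (P2). Replace the first $|t|$ coordinates of $b'$ by those of $b$. The result lies below $b$ and accepts $t$, as witnessed by $U_t$. This is a contradiction.

So $b$ accepts the root, which proves the Claim.

Now start with any $(a^0,T^0)$, and choose $(a^{m+1},T^{m+1})\le_m(a^m,T^m)$ capturing $D_m$. Let $b\in Q$ be a lower bound of the $a^m$. Define $U\subseteq\bigcap_mT^m$ by recursion on levels. If $t\in U$ has level $i$ and is free in every $T^m$, give it the successor set $A_i(b_i)$. Otherwise $t$ has the same unique successor in almost all $T^m$, and we give it that successor.

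A fixed node of $U$ in column $k$ is already fixed in $T^{k+1}$, so $U$ satisfies (P2). Thus $(b,U)$ is a condition below every $(a^m,T^m)$, and it captures every $D_m$. ∎

An order-preserving map $\pi:\sup_i\theta_i\to\nu$ acts on sequences of finite sets by $(\pi x)(i)=\pi[x(i)]$. It sends members of $X_s$ to long arrays and $y_g$ to an array, and it commutes with the operations $x(i)\mapsto x(i)^\ell$.

The next proposition is the core of the proof. Its hypothesis lets us read the name $\dot c^x$ before choosing $x$.

**Proposition 4.2.** *Let $\mathbb R=\mathbb P_s*\dot{\mathbb C}$, where $\dot{\mathbb C}$ is forced to be $\sigma$-closed. Let $\pi:\sup_i\theta_i\to\nu$ be order-preserving, and let $\kappa$ be a cardinal. Let $\dot d$ and $\dot c^x$, for $x\in X_s$, be $\mathbb R$-names for elements of $C_\nu^\omega$.*

*Suppose that $X_s$ is partitioned into at most $\theta_0$ pieces. Suppose also that for each piece $S$ there are one $\mathbb R$-name $\dot\xi$ for an element of $\kappa^\omega$ and ground-model functions $u^x:\kappa\to C_\nu$ such that*
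$$\Vdash\dot c^x=u^x\circ\dot\xi\qquad\text{for all }x\in S.$$
*Then $\mathbb R$ forces that $(\pi y_g,\dot d)$ defeats $(\pi x,\dot c^x)$ for some $x$ in the ground-model set $X_s$.*

*Proof.* Start with any condition $((a,T),\dot q)$. Take $S$ and $a'\le a$ from Lemma 3.1, and let $\dot\xi$ be the name associated with $S$.

The forcing $\dot{\mathbb C}$ adds no $\omega$-sequences. So there is $(p,\dot q')\le((a',T^{a'}),\dot q)$ forcing $\dot\xi=\dot\xi'$ and $\dot d=\dot d'$, where $\dot\xi'$ and $\dot d'$ are $\mathbb P_s$-names for elements of $\kappa^\omega$ and $C_\nu^\omega$.

By Lemma 4.1, take $(b,U)\le p$ that captures, for each $k$, the set of conditions deciding $\dot\xi'(k)$ and $\dot d'(k)$. Since $b\le^*a'$, there are $x\in S$ and $i_0$ such that $x$ fits $b$ at every $i\ge i_0$.

Call a node $t\in U$ of level $i=(k,n)$ *ready* if:

1. $i\ge i_0$ and $t$ is free in $U$;
2. $(b,U_t)$ decides $\dot\xi'(k)$ and $\dot d'(k)$, say as $\xi_t$ and $d_t$;
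3. the labels $c_t=u^x(\xi_t)$ and $d_t$ have height at most $n$.

Call $t$ *chosen* if it is ready and no proper initial segment of $t$ in the same row is ready. A branch has at most one chosen node in each row.

Consider a branch of $U$, in the ground model or in an extension, and fix $K$. Its node of level $(K,n)$ is ready for almost all $n$. Indeed, clause 1 eventually holds by (P2), and clause 2 by capturing. The decided values then stay constant along the branch, so clause 3 eventually holds too. Since each row is listed by decreasing column, we obtain:

$(*)$ For every branch of $U$ and every $K$, for almost all $n$ the branch has a chosen node in row $n$, and that node lies in a column $\ge K$.

Obtain $U'\subseteq U$ by keeping, at each chosen node $t$ of level $i=(k,n)$, only the successor given by
$$x(i)^{\operatorname{sh}(k,c_t,d_t)}.$$
This successor is available because $t$ is free and $x$ fits $b$ at $i$. By $(*)$, every branch has only finitely many chosen nodes in each column. Hence $(b,U')$ is a condition below $(b,U)$.

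Take a generic filter containing $((b,U'),\dot q')$. Then $y_g$ is a branch of $U'$. For each node $t$ of this branch, $(b,U_t)$ belongs to $g$. So if $t$ is chosen and has level $(k,n)$, then $c_t=c^x(k)$ and $d_t=d(k)$, both labels have height at most $n$, and
$$y_g(k,n)=x(k,n)^{\operatorname{sh}(k,c^x(k),d(k))}.$$
By $(*)$, the pair $(\pi y_g,d)$ defeats $(\pi x,c^x)$. ∎

## 5. A Ramsey system just above a supercompact cardinal

**Lemma 5.1.** *Let $\theta$ be an infinite cardinal, and assume GCH at all cardinals $\ge\theta$. Let $\delta>\theta$ be supercompact, let $1\le N<\omega$, and put $\rho=\delta^{+N}$. If $G$ is generic for $\operatorname{Col}(\theta^+,{<}\delta)$, then in $V[G]$ there are a ${\le}\theta$-closed preorder $Q$ with a largest element and a map $A:Q\to\mathcal P([\rho]^N)$ satisfying (R1)–(R3) for $[\rho]^N$.*

*Proof.* In $V[G]$ we have $\delta=\theta^{++}$, and GCH holds at all cardinals $\ge\theta$. The Erdős–Rado theorem gives $\rho\to(\omega)^N_\delta$. A family of fewer than $\delta$ subsets of $[\rho]^N$ induces a colouring with at most $2^{\theta^+}=\delta$ colours. Hence in $V[G]$:

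$(\dagger)$ For every family of fewer than $\delta$ subsets of $[\rho]^N$, there is an infinite $H\subseteq\rho$ such that $[H]^N$ is included in or disjoint from each member of the family.

In $V$, take $j:V\to M$ with critical point $\delta$ such that $j(\delta)>\rho^+$ and $M$ is closed under $\rho^+$-sequences. Then
$$j(\operatorname{Col}(\theta^+,{<}\delta))=\operatorname{Col}(\theta^+,{<}\delta)\times\mathbb L,\qquad \mathbb L=\operatorname{Col}(\theta^+,[\delta,j(\delta))).$$
The forcing $\mathbb L$ is ${\le}\theta$-closed in $V[G]$. If $G'$ is $\mathbb L$-generic over $V[G]$, then $j$ lifts to $j:V[G]\to M[G][G']$.

In $V[G]$ there are $\rho^+$ subsets of $[\rho]^N$, and $j[\rho^+]\in M$. So the family
$$\{j(B):B\in\mathcal P([\rho]^N)^{V[G]}\}$$
belongs to $M[G][G']$ and has size less than $j(\delta)$ there. By $(\dagger)$ and elementarity, $M[G][G']$ contains an infinite $H\subseteq j(\rho)$ homogeneous for all its members. In $V[G]$, fix an $\mathbb L$-name $\dot H$ for such a set, and define
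$$Q=\{(p,B):p\in\mathbb L,\ B\subseteq[\rho]^N,\ p\Vdash[\dot H]^N\subseteq j(B)\}.$$
Put $(p',B')\le(p,B)$ if $p'\le p$ and $B'\subseteq B$, and let $A(p,B)=B$.

The largest element is $(\emptyset,[\rho]^N)$, and (R1) is clear.

For (R2), let $(p,B)\in Q$ and $p\in G'$. In $M[G][G']$, the set $j(B)$ includes $[H]^N$ for an infinite $H$. By elementarity, $B$ has the same property in $V[G]$.

For (R3), given $(p,B)\in Q$ and $B'\subseteq[\rho]^N$, take $p'\le p$ deciding whether $[\dot H]^N\subseteq j(B')$. Then $(p',B\cap B')$ or $(p',B\setminus B')$ belongs to $Q$.

Finally, a decreasing sequence $\langle(p_\alpha,B_\alpha)\rangle$ of length at most $\theta$ has the lower bound $(\bigcup_\alpha p_\alpha,\bigcap_\alpha B_\alpha)$. Here we use $j(\bigcap_\alpha B_\alpha)=\bigcap_\alpha j(B_\alpha)$, which holds because $\theta<\delta$. ∎

**Proposition 5.2.** *Under the hypotheses of Theorem A, there is a forcing extension $V_1$ with a cardinal $\kappa$ such that:*

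1. *$\kappa$ is supercompact;*
2. *GCH holds at all cardinals $\ge\kappa$;*
3. *there is a Ramsey system with $\theta_0=\kappa^+$ and $\sup_i\theta_i=\kappa^{+\omega}$.*

*Proof.* Let $\kappa<\delta_0<\delta_1<\cdots$ be supercompact. By Laver's theorem [La], a forcing of size $\kappa$ makes the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing. This preparation preserves GCH at cardinals $\ge\kappa$ and the supercompactness of each $\delta_i$.

After the preparation, put $\theta_0=\kappa^+$ and $\theta_{i+1}=\delta_i^{+N_i}$. Force with the full-support iteration of length $\omega$ whose $i$-th iterand is $\operatorname{Col}(\theta_i^+,{<}\delta_i)$. Call the resulting model $V_1$. The iteration is $\kappa$-directed closed, so clause 1 holds.

The forcing before stage $i$ has size less than $\theta_i$. It preserves the supercompactness of $\delta_i$ and GCH at cardinals $\ge\kappa$. So Lemma 5.1 provides $Q_i$ and $A_i$ immediately after stage $i$. The rest of the iteration is ${\le}\theta_{i+1}$-closed. It therefore adds no subsets of $Z_i$ and no $\theta_i$-sequences from $Q_i$, and the required properties of $Q_i$ and $A_i$ persist. In $V_1$ we have $\delta_i=\theta_i^{++}$ and $\theta_{i+1}=\theta_i^{+(N_i+2)}$. This gives clause 3.

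Let $\lambda=\sup_i\theta_i$. The same factorization gives GCH on $[\kappa,\lambda)$. The iteration adds no $\omega$-sequences and $\lambda$ is a strong limit cardinal, so $2^\lambda=\lambda^\omega=\lambda^+$. The iteration has size $\lambda^+$, so GCH also holds at all larger cardinals. ∎

## 6. Proof of Theorem A

Work in $V_1$. Let $s^*$ be the Ramsey system of Proposition 5.2, and put $X=X_{s^*}$ and $\lambda=\kappa^{+\omega}$. Let $\mathcal S$ be the set of all Ramsey systems in $V_\kappa$. For $s\in\mathcal S$ put
$$\mathbb R_s=\mathbb P_s*\dot{\operatorname{Col}}(\omega_1,\kappa),$$
where the $\sigma$-closed collapse is computed in the extension by $\mathbb P_s$.

Since $\mathbb P_s\in V_\kappa$ and $\kappa$ is inaccessible, we may take $\mathbb R_s$ to have size $\kappa$. It forces CH, turns $\kappa^+$ into $\aleph_2$, and preserves all larger cardinals. Counting names shows that it forces GCH. In particular, it forces $\lambda=\aleph_\omega$.

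We claim that some $\mathbb R_s$ forces the conclusion of Theorem A. Suppose not. By homogeneity, "there is a P-point" has Boolean value $0$ or $1$ in each $\mathbb B_\nu$. So for each $s\in\mathcal S$ we can choose a condition $p_s\in\mathbb R_s$, a cardinal $\nu_s\ge\lambda$ and a name $\dot W_s$ such that
$$p_s\Vdash\text{“$\dot W_s$ is a $\mathbb B_{\nu_s}$-name for a P-point”.}$$

**Step 1: colouring by names.** Let $x\in X$ and $s\in\mathcal S$. By Lemma 2.1, there is an $\mathbb R_s$-name $\dot c^x_s$ for an element of $C_{\nu_s}^\omega$ that $p_s$ forces to be a $\dot W_s$-certificate for $x^0$.

Since $|\mathbb R_s|=\kappa$, the terms of $\dot c^x_s$ have at most $\kappa$ possible values. So there are a function $u^x_s:\kappa\to C_{\nu_s}$ in $V_1$ and a nice $\mathbb R_s$-name $\dot\xi^x_s$ for an element of $\kappa^\omega$ such that
$$\Vdash\dot c^x_s=u^x_s\circ\dot\xi^x_s. \tag{3}$$
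For each $s$ there are at most $2^\kappa$ such nice names, and $|\mathcal S|\le\kappa$. Thus the sequence $\langle\dot\xi^x_s:s\in\mathcal S\rangle$ takes at most $2^\kappa=\kappa^+$ values as $x$ varies. Fix $\chi:X\to\kappa^+$ such that
$$\chi(x)=\chi(x')\ \Longrightarrow\ \dot\xi^x_s=\dot\xi^{x'}_s\ \text{ for all }s\in\mathcal S. \tag{4}$$

**Step 2: reflection.** We show that there are $s\in\mathcal S$, with cardinals $\theta^s_i$, and an order-preserving map $\pi:\sup_i\theta^s_i\to\lambda$ such that:

$(\ddagger)$ $\pi x\in X$ for all $x\in X_s$, and the map $x\mapsto\chi(\pi x)$ takes at most $\theta^s_0$ values on $X_s$.

Take a limit ordinal $\eta$ with $s^*\in V_\eta$. Take $j:V_1\to M$ with critical point $\kappa$ such that $j(\kappa)>\eta$ and $M$ is closed under $|V_\eta|$-sequences. In $M$, the sequence $s^*$ is a Ramsey system of rank below $j(\kappa)$, with first cardinal $\kappa^+$. The map $\pi^*=j{\restriction}\lambda$ belongs to $M$.

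Each $x\in X$ is an $\omega$-sequence of finite sets, so $\pi^*x=j(x)\in j(X)$. Hence
$$j(\chi)(\pi^*x)=j(\chi(x)),$$
and this takes at most $\kappa^+$ values. So $s^*$ and $\pi^*$ witness in $M$ the image under $j$ of the desired statement. The statement follows by elementarity.

**Step 3: the contradiction.** Fix $s$ and $\pi$ as in Step 2. By Lemma 2.1, there is an $\mathbb R_s$-name $\dot d$ for an element of $C_{\nu_s}^\omega$ that $p_s$ forces to be a $\dot W_s$-certificate for the array $\pi y_g$.

Partition $X_s$ according to the value of $\chi(\pi x)$. By $(\ddagger)$, (3) and (4), Proposition 4.2 applies to $\dot d$ and the names $\dot c^{\pi x}_s$ for $x\in X_s$.

Pass to an $\mathbb R_s$-generic extension whose generic filter contains $p_s$. There, for some $x\in X_s$, the pair $(\pi y_g,d)$ defeats $(\pi x,c^{\pi x}_s)$. But $d$ and $c^{\pi x}_s$ are certificates for $\pi y_g$ and $(\pi x)^0$ with respect to the same name for a P-point. This contradicts Lemma 2.2, applied in that extension. Theorem A follows. ∎

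## 7. Proof of Theorem B

A family $\mathcal K\subseteq[\nu]^\omega$ is a *cofinal Kurepa family* if every countable $z\subseteq\nu$ is included in a member of $\mathcal K$ and has only countably many traces $z\cap a$ with $a\in\mathcal K$.

We use the following theorem of Todorcevic ([To, §7.6]; see also [Br, §2]). If $\square_\mu$ holds and $\operatorname{cf}([\mu]^\omega,\subseteq)=\mu^+$ for every singular $\mu$ of countable cofinality, then every infinite cardinal carries a cofinal Kurepa family. By Jensen's covering theorem, these hypotheses hold if $0^\#$ does not exist. So Theorem B reduces to the next proposition.

**Proposition 7.1.** *If CH holds and there is a cofinal Kurepa family $\mathcal K\subseteq[\nu]^\omega$, then $\mathbb B_\nu$ forces that there is a P-point.*

*Proof.* For each countable $z\subseteq\nu$, fix a bijection $e_z:|z|\to z$. For $a\in\mathcal K$, the set
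$$R_a=\{e_a^{-1}\circ e_{a\cap b}:b\in\mathcal K\}$$
is countable, and we regard its members as reals. Let $r_a$ be the real coding $\langle r_{e_a(m)}:m<\omega\rangle$.

Let $M$ be a countable set of reals in the ground model. In the extension, let $E(M)$ be the set of reals arithmetical in finitely many members of
$$M\cup\{r_a:a\in\mathcal K,\ R_a\subseteq M\}.$$
The relation $\{(m,n):e_a(m)=e_b(n)\}$ is determined by one member of $R_a$ and one member of $R_b$. So the finite tuples of reals $r_a$ with $R_a\subseteq M$ have only countably many joint distributions. The members of $E(M)$ are therefore given by ground-model random variables with only countably many distributions. By Borel–Cantelli and diagonalization, one strictly increasing ground-model function $f_M$ is forced to eventually exceed every member of $E(M)\cap\omega^\omega$.

By CH, write the ground-model reals as an increasing union of countable sets $M_\alpha$, for $\alpha<\omega_1$, with $f_\alpha=f_{M_\alpha}\in M_{\alpha+1}$. Put $E_\alpha=E(M_\alpha)$. Approximating measurable sets by clopen sets shows that every real of the extension is arithmetical in some $r_a$ together with a ground-model real. So every real belongs to some $E_\alpha$.

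We now follow Cohen's construction [Co]. In the extension, build an increasing sequence of nonprincipal ultrafilters $W_\alpha$ on the Boolean algebras $\mathcal P(\omega)\cap E_\alpha$. Choose $W_0$ arbitrarily, and at limit stages extend the union of the earlier ultrafilters.

Given $W_\alpha$, consider the decreasing sequences $\vec Y=\langle Y_k:k<\omega\rangle$ of members of $W_\alpha$ that are coded in $E_\alpha$. For each of them put
$$\Delta(\vec Y)=\bigcup_k\big(Y_k\cap f_\alpha(k)\big)\in E_{\alpha+1}.$$
This set is almost included in every $Y_k$. It is infinite, because $f_\alpha$ eventually exceeds the function $k\mapsto\min(Y_k\setminus k)$. The sequences considered are closed under termwise intersection, $\Delta$ is monotone, and $\Delta$ sends a constant sequence to its value. So the sets $\Delta(\vec Y)$ generate a proper filter including $W_\alpha$. Extend this filter to $W_{\alpha+1}$.

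The union $W=\bigcup_\alpha W_\alpha$ is a nonprincipal ultrafilter. Every decreasing sequence $\vec Y$ in $W$ is coded in some $E_\alpha$, and then its terms lie in $W_\alpha$. The set $\Delta(\vec Y)$ formed at that stage belongs to $W$. Hence $W$ is a P-point. ∎
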